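# The critical density of random Burnside groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a free Burnside group of rank at least two and large odd exponent, with cogrowth $\eta$. We prove that the quotient of $B$ by random words at Gromov density $d$ is infinite for every $d<1-\eta$. It is known to be trivial for $d>1-\eta$, so this determines the critical density and answers a question of Kharlampovich and Miasnikov. For relators drawn from a ball of $B$, and in the triangular model, the critical density is $1/2$. One absolute lower bound on the exponent works for all ranks and densities. We also answer a question of Gruber and Mackay.

## 1. Introduction

Let $F$ be the free group on $\mathcal X=\{x_1,\dots,x_m\}$, where $m\ge2$. Put $q=2m-1$ and $B=F/F^n$. Given a finite set $\Sigma$ of words or elements of $B$, and a density $d\in[0,1)$, let $R$ consist of $\lfloor|\Sigma|^d\rfloor$ independent uniform elements of $\Sigma$. We study
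$$Q=B/\langle\!\langle R\rangle\!\rangle$$
in the following models.

- **Gromov model:** $\Sigma$ is the set of cyclically reduced words of length $\ell$, and $\ell\to\infty$.
- **Sphere and ball models:** $\Sigma$ is the sphere or ball of radius $\ell$ in $B$, and $\ell\to\infty$.
- **Triangular model:** $\Sigma$ is the set of cyclically reduced words of length $3$, and $m\to\infty$.

If $c_k$ counts the reduced words of length $k$ that are trivial in $B$, the cogrowth is $\eta=\lim_k\frac1{2k}\log_qc_{2k}$. It exceeds $1/2$ and tends to $1/2$ as odd $n\to\infty$; see [KM, §8].

### Previous results

Ollivier [O1] found the critical densities for quotients of torsion-free hyperbolic groups: $1-\eta$ for reduced words and $1/2$ for geodesic words. His proof of infiniteness needs hyperbolicity, which $B$ lacks. For Burnside groups the best results were the following.

- Kharlampovich and Miasnikov [KM] proved, for large odd $n$, that in the Gromov model $Q$ is infinite below a small density $d_0(m)$ and trivial for $d>1-\eta$. They ask whether it is infinite for all $d<1-\eta$ [KM, Question 1]. They also leave open whether every $d<1/2$ can be reached when $n$ may depend on $d$. In the sphere model they treat a bounded number of relators.
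- Gruber and Mackay [GM], building on Coulon and Gruber [CG], proved that in the triangular model $Q$ is infinite for $d<(11-\sqrt{41})/12\approx0.383$ and $n\ge n_0(d)$. They ask whether this holds for all $d<1/2$ [GM, Question 1.6].

### New results

**Theorem A.** *There is an absolute constant $n_0$ such that the following hold for every odd $n\ge n_0$.*

1. *In the Gromov model, let $m\ge2$ and $d<1-\eta$. There are $c,\kappa>0$ such that, for large $\ell$, with probability at least $1-e^{-c\ell}$, the group $Q$ is infinite and $B\to Q$ is injective on the ball of radius $\kappa\ell$.*
2. *The same holds in the sphere and ball models for every $d<1/2$.*
3. *In the triangular model, for every $d<1/2$, the group $Q$ is infinite with probability tending to $1$.*

*The critical density is therefore exactly $1-\eta$ in the Gromov model, and exactly $1/2$ in the ball and triangular models.*

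**Theorem B.** *For every $d_0<1/2$ there is $n_1$ such that, for all $d\le d_0$ and all $n\ge n_1$, odd or even, the triangular group $Q$ is infinite with probability tending to $1$.*

We make no claim at the critical density itself.

### Method

In Theorem A the exponent is fixed before the density. The hyperbolicity constants of random groups blow up near the threshold, so theorems on periodic quotients of hyperbolic groups would require exponents tending to infinity.

Instead we lift equations. Section 3 shows that $Q$ does not collapse if bounded systems of equations that hold modulo boundedly many relators can be lifted to $B$ with some control on length. The constants in this control may be arbitrarily bad compared with $n$. Section 4 parametrises solutions of bounded systems in $B$ by free letters, with negligible loss of entropy. Section 5 spends these letters to kill the relators. Section 6 shows that there are enough of them below the critical density.

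We use the iterated small cancellation of Delzant–Gromov and Coulon [DG, C]. Proposition 2.5 is inspired by the canonical representatives of [RS], the canonical forms of [ART] and the standard paths of [BBFS]. Lifting of equations appears for ordinary random groups in [Ma, KMS] and for Burnside groups in [CS]. Section 5 combines Ollivier's ordering of relators by multiplicity [O1] with Knuth's version of Dijkstra's algorithm [Kn].

**Conventions.** Except in the proof of Theorem B, $n$ is odd and large. Generating sets are finite, symmetric and contain $1$. A subset of a group and its image in a quotient have the same name. We write $\widehat P=\{u^k:u\in P,\ |k|\le n\}$, and $\tau$ denotes stable translation length. Constants in $O(\cdot)$ are absolute. Standard facts about hyperbolic spaces are used freely.

## 2. Iterated small cancellation

### 2.1 Good pairs

For an isometric action, let $\mathrm{Fix}_t(x,y)$ be the set of elements moving both $x$ and $y$ by at most $t$. Call a set *linear* if it generates a trivial or infinite cyclic group. For $u$ of infinite order in a hyperbolic group, $E(u)$ is the maximal virtually cyclic subgroup containing $u$.

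**Definition 2.1.** A group with generating set $(\Gamma,S)$ is *$A$-good* if:

- (G1) its Cayley graph is $A$-hyperbolic;
- (G2) every element of finite order has order dividing $n$;
- (G3) $\mathrm{Fix}_t(x,y)$ is linear whenever $t\ge1$ and $d(x,y)\ge At$.

Let $\iota(\Gamma,S)$ be the infimum of $\tau$ over elements of infinite order.

**Lemma 2.2.** *There is an absolute $c_0\ge100$ with the following property. Let a group without involutions act properly and cocompactly on a proper geodesic $\delta$-hyperbolic space. Suppose $\mathrm{Fix}_{c_0\delta}(x,y)$ is linear whenever $d(x,y)\ge L_0$. Then every $E(u)$ is cyclic, and $\mathrm{Fix}_t(x,y)$ is linear whenever $d(x,y)\ge L_0+c_0(t+\delta)$.*

*Proof.* A finite normal subgroup of $E(u)$ moves the points of an axis by $O(\delta)$, so it is trivial. As there are no involutions, $E(u)$ is cyclic.

Away from the $O(t+\delta)$-neighbourhood of the ends, each $g\in\mathrm{Fix}_t(x,y)$ acts on $[x,y]$ as a translation, up to an error $O(\delta)$. The amount of translation is $O(\delta)$ if $g$ has finite order. In that case $g$ moves a middle segment of length $L_0$ by at most $c_0\delta$, so $g=1$.

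For $g,g'\in\mathrm{Fix}_t(x,y)$, the same middle segment is moved at most $c_0\delta$ by $f=[g,g']$, $gfg^{-1}$ and $g'fg'^{-1}$. If $f\ne1$, it follows that $g,g'\in E(f)$, which is abelian, a contradiction. So the elements of $\mathrm{Fix}_t(x,y)$ commute, and lie in $E(g)$ for any nontrivial one $g$. ∎

### 2.2 One step

Let $\Gamma$ act properly and cocompactly on a proper geodesic $\delta$-hyperbolic space $X$. Take finitely many conjugacy classes of infinite cyclic subgroups $\langle h\rangle=E(h)$. Each subgroup preserves its *cylinder* $Y_h$, a strongly quasiconvex set at Hausdorff distance $O(\delta)$ from an axis.

Attach a hyperbolic cone of radius $\rho$ to each cylinder, obtaining $\dot X$. Let $\mathcal K$ be the subgroup generated by all the $h^n$, and put $\bar\Gamma=\Gamma/\mathcal K$ and $\bar X=\dot X/\mathcal K$. Points of $X$ and their images are *base points*.

By construction, apices are at distance $\rho$ from the base and at least $2\rho$ from each other. Base points at distance less than $2\rho$ in $\dot X$ are within $\pi\sinh\rho$ in $X$. The same bound holds for the radial projections of the ends of a geodesic in a cone that misses the apex.

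**Small cancellation theorem** ([C, §3 and Theorem 6.11]; see also [CS, Theorem A.3]). *There are absolute constants $\delta_0,\delta_1,\Delta_0,\rho_0>0$ as follows. Suppose that $\rho\ge\rho_0$, that $\delta\le\delta_0$, that the $5\delta$-neighbourhoods of distinct cylinders meet in diameter at most $\Delta_0$, and that all $\tau(h^n)\ge10\pi\sinh\rho$. Then:*

1. *$\bar X$ is proper and geodesic with $\delta_1$-thin triangles, and $\bar\Gamma$ acts properly and cocompactly.*
2. *Apex stabilisers in $\bar\Gamma$ are the groups $\langle h\rangle/\langle h^n\rangle$.*
3. *Away from the apices, $\mathcal K$ acts freely and $\dot X\to\bar X$ is a covering. It maps $B(x,r)$ isometrically onto $B(\bar x,r)$ if $r\le\rho/20$ and $x$ is at least $2r$ from the apices.*

We assume $\delta_1\ge1$ and fix an absolute $\rho\ge\max(\rho_0,10^3c_0\delta_1)$. The next proposition is a version of Coulon's induction step in which we may choose what to kill.

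**Proposition 2.3.** *There are absolute constants $a,c$ as follows. Let $(\Gamma,S)$ be $A$-good, with $A\ge2$. Let $\Lambda$ be an integer with $A^c\le\Lambda\le n^{1/c}$ and $\iota(\Gamma,S)\ge\Lambda^{-12}$. For $P\subset S$, let $\bar\Gamma$ be obtained by killing $E(u)^n$ for all $u\in P$ of infinite order. Let $\bar S$ be a generating set with*
$$S^\Lambda\cup\widehat P\subset\bar S\subset(S^\Lambda\cup\widehat P)^{10}.$$

*(a) The pair $(\bar\Gamma,\bar S)$ is $a$-good, and $S^\Lambda$ injects into $\bar\Gamma$.*

*(b) If $\bar g$ has infinite order and $\tau_{\bar S}(\bar g)\le1/a$, then $\bar g$ has a preimage $g$ with $\tau_S(g)\le a\Lambda\,\tau_{\bar S}(\bar g)$.*

*Proof.* Let $X$ be the Cayley graph scaled by $1/\Lambda$, with identity vertex $o$, and put $\delta=A/\Lambda$. By Lemma 2.2,
$$\mathrm{Fix}_t(x,y)\text{ is linear whenever }d_X(x,y)\ge c_0t+2c_0A^2/\Lambda.\tag{1}$$
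For $u$ of infinite order we also have
$$d_X(x,Y_u)\le d_X(x,ux)+1.\tag{2}$$
Indeed, $d(x,u^2x)\le d(x,ux)+\tau(u)+O(\delta)$. After $O(\log\Lambda)$ squarings we reach a power $g$ with $\tau(g)\ge100\delta$, and such a power satisfies $d(x,gx)\ge2d(x,Y_u)-O(\delta)$. Since $O(\delta\log\Lambda)\le1$, this gives (2).

Use the conjugates of the groups $E(u)$, $u\in P$. Each $u$ moves points near its cylinder by $O(\delta)$. By (1), the overlaps of distinct cylinders are $O(A^2/\Lambda)$. Also $\tau(h^n)\ge n\Lambda^{-13}$. So the small cancellation theorem applies, and its third part shows that $S^\Lambda$ injects.

*The orbit map $(\bar\Gamma,\bar S)\to\bar X$ is a quasi-isometry with absolute constants.* If $u\in P$ has infinite order, its powers move $o$ by $O(1)$ in $\dot X$, by (2). If $u\ne1$ has finite order, some point is moved $O(\delta)$ by all its powers, and (1) puts this point within $O(A^2/\Lambda)$ of $o$. Thus $\bar S$ moves $o$ by $O(1)$.

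Conversely, lift a geodesic from $o$ to $\bar go$. Cut it at base points into $O(d(o,\bar go)+1)$ pieces, each shorter than $2\rho$ or a single cone crossing. The ends of a piece are either $O(1)$ apart in $X$ or lie in one cylinder. By (2), $\langle u\rangle o$ is $O(1)$-dense in $Y_u$ for $u\in P$. So each piece costs $O(1)$ letters of $\bar S$. This proves the claim, and hence (G1).

*Lifting isometries.* Put $t_0=c_0\delta_1$, and call the closed $\rho/2$-balls about the apices *tips*. Suppose a path in $\bar X$ avoids the interiors of the tips and $\bar g$ moves each of its points by at most $2t_0$. By the local isometry property, a unique preimage $g$ does the same to a given lift of the path. If $\bar g,\dots,\bar g^k$ all move one of its points by at most $t_0$, then by induction $g,\dots,g^k$ do the same to the lifted point.

*(G2).* If $\bar g$ has finite order, some point $z$ is moved at most $t_0$ by all its powers. If $z$ is in a tip, then $\bar g$ fixes the apex. Otherwise the lift of $\bar g$ has the same finite order. In both cases the order divides $n$.

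*(G3).* Let $\gamma$ be a geodesic in $\bar X$ whose length exceeds a large absolute constant. Let $U$ be the set of elements moving its ends by at most $t_0$. They move all its points by at most $2t_0$.

Suppose $\gamma$ meets a tip. Follow $\gamma$ from the boundary of that tip towards its farther end, stopping if another tip is met, and lift this segment. The lift $g$ of any $\bar g\in U$ fixes an apex. Either it fixes a second apex, or it moves a base point far from the cylinder by at most $\pi\sinh\rho$ in $X$. Distinct apex stabilisers in $\Gamma$ meet trivially, so by (2) we get $g=1$ in both cases.

Suppose $\gamma$ meets no tip. Lift it and apply (1) to two distant base points on it. The lifts of the elements of $U$ form a linear set, so $\langle U\rangle$ is cyclic.

If $\bar g\in U$ has finite order, apply these two cases to the geodesic from its point $z$ to the farther end of $\gamma$. Either $\bar g=1$, or it has a lift of finite order in a linear set, and again $\bar g=1$. Thus $U$ is linear. Lemma 2.2 and the quasi-isometry give (G3).

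*(b).* The powers $\bar g^k$ with $k\le\delta_1/\tau_{\bar X}(\bar g)$ move a base point on an axis by at most $t_0$. The corresponding powers of the lift $g$ move a point of $X$ by at most $\pi\sinh\rho$. Hence $\tau_X(g)=O(\tau_{\bar X}(\bar g))$. ∎

By Lemma 2.2 we may assume that free groups with their standard generators are $a$-good.

A *tower* with parameter $\Lambda$ over $(\Gamma_0,S_0)$ is a sequence of generating sets $S_j$ and subsets $P_j$ with
$$S_{j-3}\subset P_j\subset S_j,\qquad S_j^\Lambda\cup\widehat P_j\subset S_{j+1}\subset(S_j^\Lambda\cup\widehat P_j)^{10},$$
where $S_j=\{1\}$ for $j<0$. The group $\Gamma_{j+1}$ is obtained from $(\Gamma_j,P_j)$ as in Proposition 2.3.

**Lemma 2.4.** *Let $(\Gamma_0,S_0)$ be $A$-good with $\iota\ge1/A$, where $A\ge a$ and $A^c\le\Lambda\le n^{1/c}$. In any tower, $(\Gamma_j,S_j)$ is $a$-good with $\iota\ge\Lambda^{-12}$ for all $j\ge1$. The direct limit is $\Gamma_0/\Gamma_0^n$, and $S_j^\Lambda\subset\Gamma_j$ injects into it for all $j\ge0$.*

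*Proof.* To continue the induction we only need the bound on $\iota$. Suppose $g\in\Gamma_j$ has infinite order and $\tau(g)<(a\Lambda)^{-6}$. Apply Proposition 2.3(b) five times, or until $\Gamma_0$ is reached. The resulting preimage has $\tau<1/(a\Lambda)$.

This is impossible in $\Gamma_0$. In $\Gamma_{j-5}$ it makes the preimage conjugate into $S_{j-5}^{O(a)}\subset S_{j-4}\subset P_{j-1}$. Then $g$ has finite order, a contradiction.

Every element eventually lies in some $P_j$, which identifies the limit. Injectivity follows by iterating Proposition 2.3(a). ∎

### 2.3 A section with at most three defects

**Proposition 2.5.** *In Proposition 2.3 the constants can be chosen so that there is a set-theoretic section $s:\bar\Gamma\to\Gamma$, with $s(\bar u)=u$ for $u\in S$, satisfying the following. Lengths are taken in $S$ and $\bar S$.*

- *(S1) The element $s(f)s(g)s(fg)^{-1}$ is a product of at most three conjugates of elements $h^n$, where $h$ generates some $E(u)$, $u\in P$. Here $|h|\le n$, and the conjugators have length at most $n^2(|f|+|g|)$.*
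- *(S2) There is an edge path from $1$ to $s(g)$, of length at most $n^2|g|$, whose image stays within distance $a$ of any geodesic $[1,g]$.*
- *(S3) If a word $w$ in $S$ has $s(\bar w)\ne w$ in $\Gamma$, then some subword $v$ has at least $\Lambda^5(|\bar v|+1)$ letters.*

*Proof.* Call a quantity *small* if it is $O(\Lambda^{13})$. Small quantities are negligible compared with $n$.

*Angles.* Give each point of $Y_h$ an integer coordinate: the index $k$ of a nearest point $h^ky_0$ in a fixed orbit on $Y_h$. Make the choices equivariantly, so that $h$ adds $1$ and differences of coordinates are $\Gamma$-invariant. Points at distance $O(1)$ have a small coordinate difference. Radial projection gives coordinates in $\mathbb Z/n$ on each punctured cone of $\bar X$. A path in such a cone has an integer change of coordinate, which is small if the path is a geodesic.

Let $v$ be an apex of $\bar X$, and let $x,y$ be base points or other apices. Let $\Theta_v(x)\subset\mathbb Z/n$ be the set of coordinates of the initial directions of all geodesics from $v$ to $x$. We claim:
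$$\text{if some geodesic }[x,y]\text{ misses }v,\text{ then }\Theta_v(x)\cup\Theta_v(y)\text{ has small diameter.}\tag{3}$$
Take points at distance $10\delta_1$ from $v$ on any $[v,x]$ and $[v,y]$. Either they are within $\delta_1$ of each other, or both are within $\delta_1$ of $[x,y]$. So at most three geodesics in the punctured cone join them, which proves (3).

In particular $\Theta_v(x)$ lies in a small arc. Let $p_v(x)$ be its first element in that arc. Let $\alpha_v(x,y)$ be the integer in $(-n/2,n/2)$ representing $p_v(y)-p_v(x)$. This angle is invariant under $\bar\Gamma$, and is antisymmetric because $n$ is odd.

*The section.* Given a geodesic $[x,y]$ between base points, replace its passage through each apex $v$ by a detour in the punctured ball $B(v,\delta_1)$. Choose the detour to change the coordinate by $\alpha_v(x,y)$, up to a small error. The resulting path lifts through the covering. For each $g$ choose a geodesic $[o,go]$, and define $s(g)o$ to be the end of its lift from $o$. The local isometry property gives $s(\bar u)=u$ for $u\in S$.

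Cut the lift into $O(|g|)$ pieces as in the proof of Proposition 2.3. Each piece can be replaced by an edge path of length $O(\Lambda+n)$ whose image in $\bar X$ has diameter $O(1)$. This proves (S2).

*Exceptional apices.* For the triangle $(x,y,z)=(o,fo,fgo)$, call $v$ *exceptional* if
$$\alpha_v(x,y)+\alpha_v(y,z)+\alpha_v(z,x)\ne0.$$
The sum is then $\pm n$, so two of the angles have absolute value at least $n/4$. Suppose these are $\alpha_v(x,y)$ and $\alpha_v(z,x)$. By (3), $v$ lies on every geodesic from $x$ to $y$ or to $z$.

Suppose another apex $v'$, farther from $x$, also lies on all those geodesics. Then $\Theta_v(y)=\Theta_v(v')=\Theta_v(z)$, and the sum at $v$ is zero. So $v$ is the farthest such apex from $x$. There is therefore at most one exceptional apex for each corner.

At each exceptional apex, change the detour of one side through it by $\pm n$, so that the sum becomes zero. Each change multiplies the lifted element by a conjugate of some $h^n$. The length bounds in (S1) follow from (2) and the estimate for (S2). It remains to show that the modified triangle lifts to a closed loop.

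*Closing the triangle.* For each apex $v$, take the convex hull, in the comparison tripod, of the images of all points of the sides within $10\delta_1$ of $v$. Its preimage lies in $B(v,40\delta_1)$, so these hulls are disjoint. Cut the triangle along geodesics of length at most $\delta_1$ over the boundary points of the hulls.

The loop cut out near $v$ lies in the punctured cone. Its change of coordinate is a multiple of $n$, and differs by a small amount from the adjusted sum of angles. So the change is zero, and the loop lifts to a loop. The rest of the triangle splits into loops of length at most $4\delta_1$, each through a point at least $10\delta_1$ from all apices. These lift by the local isometry property. This proves (S1).

*(S3).* If there is no such subword, $w$ traces a $\Lambda^{O(1)}$-quasigeodesic through base points of $\bar X$. Its Morse constant $\mu$ is $\Lambda^{O(1)}$. For any apex $v$, only $\Lambda^{O(1)}$ edges lie between the first and last visits to $B(v,\mu+1)$. Apply (3) to each of these edges and to the parts before and after them. All angles between vertices of the path are then at most $\Lambda^{O(1)}<n/4$. So no triangle of such vertices has an exceptional apex, and $s(\bar w)=w$ by induction on the length of $w$. ∎

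## 3. A local-to-global criterion

From now on
$$\Lambda=\lceil\log n\rceil^2,\qquad W=\Lambda^4.$$
Any quantity $\Lambda^{O(1)}$ is less than $n$ once $n$ exceeds an absolute constant.

### 3.1 Expressions

An *expression* is a string of *blocks*. A block is either a letter of $\mathcal X^{\pm1}$, of cost $1$, or a power $(U)^k$ of a nonempty expression, with $|k|\le n$, of cost $W\operatorname{cost}(U)$. The cost of a string is the sum of the costs of its blocks.

Let $D(L)\subset F$ be the set of values of expressions of cost at most $L$. There are at most $e^{C_0L}$ such expressions, where $C_0=C_0(m,n)$.

Given $K,\ell\ge1$ and a symmetric set $Z\subset D(K\ell)$, we may also allow the elements of $Z$ as *extra letters* of cost $\ell/K$. Write $D'(L)$ for the resulting sets of values.

**Lemma 3.1.** *There is a tower over $F$ with $D(\Lambda^{j-1})\subset S_j\subset D'(\Lambda^j)$ for all $j$. Moreover $D'(\Lambda^{j-1})\subset S_j$ whenever $\Lambda^j\ge\lambda_0\ell$, where $\lambda_0\ge\Lambda$ depends only on $K$ and $n$.*

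*Proof.* Start from $S_0=\mathcal X^{\pm1}\cup\{1\}$ and put
$$P_j=S_j\cap D'(\Lambda^{j-3}),\qquad S_{j+1}=D'(\Lambda^{j+1})\cap\bigl(S_j^{10\Lambda}\cup\widehat P_j\bigr).$$
This is a tower. Let $\mathcal D$ be $D$ or $D'$. Let $L$ be at least the cost of each of its letters, and let $L'\le\min(\Lambda^j,2\Lambda L)$. Then
$$\mathcal D(L)\subset S_j\ \text{ and }\ \mathcal D(L'/W)\subset S_{j-1}\quad\Longrightarrow\quad\mathcal D(L')\subset S_{j+1}.$$
Indeed, an expression of cost at most $L'$ splits into at most $4\Lambda+1$ parts. Each part has cost at most $L$ or is a single power of an element of $\mathcal D(L'/W)\subset P_{j-1}$. So each part lies in $S_j$.

Induction gives $D(\Lambda^{j-1})\subset S_j$. Next let $j_0$ be least with $\Lambda^{j_0-2}\ge K^2\ell$. Then $D'(\ell)\subset D(K^2\ell)\subset S_{j_0-1}$. Put $L_{j_0-1}=L_{j_0}=\ell$ and $L_{j+1}=\min(\Lambda^j,2\Lambda L_j)$ for $j\ge j_0$. Since $L_{j+1}/W\le L_{j-1}$, induction gives $D'(L_j)\subset S_j$. After $O(\log(K\Lambda))$ steps we have $L_j=\Lambda^{j-1}$. ∎

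The distortion $K$ thus affects only the scale $\lambda_0$, and not the hyperbolicity constants. We call the tower with $Z=\varnothing$ the *standard tower*.

### 3.2 The criterion

Let $R$ be any set of words of length at most $\ell$, and $Q=B/\langle\!\langle R\rangle\!\rangle$. Let $\mathcal N(M)\subset F$ consist of the elements equal in $B$ to a product of at most $M$ terms $ur^{\pm1}u^{-1}$, with $r\in R$ and $u\in D(M\ell)$. Write $D_K$ for $D'$ when $Z=D(K\ell)\cap\mathcal N(K)$.

**Definition 3.2.** The set $R$ is *$(K,\lambda,N,M)$-liftable* if the following holds. Take $L\in[\ell,\lambda\ell]$, elements $g_1,\dots,g_n\in D(L)$, and at most $M$ words $w$ of length at most $M$ with $w(g_1,\dots,g_n)\in\mathcal N(M)$. Then there are $g_i'\in D_K(2L)$ such that $g_i'g_i^{-1}\in\mathcal N(N)$ and all $w(g_1',\dots,g_n')$ are trivial in $B$.

**Theorem 3.3.** *Given $n$, $K$, $\lambda\ge\lambda_0(K,n)$ and $N$, there is $M$, independent of $m$, $\ell$ and $R$, with the following property. If $R$ is $(K,\lambda,N,M)$-liftable, then every element of $D(\lambda\ell/\Lambda)$ that is trivial in $Q$ lies in $\mathcal N(M)$.*

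We use the Gromov–Papasoglu local-to-global principle ([Pa]; quantitatively, [O2, Theorem 60]) in the following form. There is an absolute $c_1$ such that, for a finite presentation with relators of length at most $A\ge2$, the following holds. If every null word of length and area at most $A^{c_1}$ has area at most its length, then every null word $w$ has area at most $A^{c_1}|w|$, and the Cayley graph is $A^{c_1}$-hyperbolic.

*Proof.* Choose $L=\Lambda^{J-3}\in(\lambda\ell/\Lambda,\lambda\ell]$ and put $\Omega=\widehat{D(L)}$. Grouping blocks shows that $D(WL)\subset\Omega^{3W}$.

An expression for an element of $D_K(WL)$ has boundedly many extra letters, each inside boundedly many powers. Deleting them changes its value by an element of $\mathcal N(N_1)$, with $N_1$ depending only on $n,K,\lambda$. For a sufficiently large $N_2=N_2(n,K,\lambda,N)$, define
$$\Gamma=\langle\,\Omega\mid\text{all words of length at most }\Lambda^5\text{ with value in }\mathcal N(N_2)\,\rangle.$$
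Expressions are built by relations of length three in $\Omega$. So $\Gamma$ is a quotient of $F/\langle\!\langle R\rangle\!\rangle$, compatibly with $\Omega$. Choose $M\ge n^2$ so that every null word of length and area at most $n^3$ has value in $\mathcal N(M)$. We will show that $(\Gamma,\Omega)$ is $\Lambda^{O(1)}$-good.

*Lifting relations.* Take words in $\Omega$ of total length $\Lambda^{O(1)}$ with values in $\mathcal N(M)$. Write their letters as $u_i^{k_i}$ with $u_i\in D(L)$, and apply liftability. In the tower of Lemma 3.1 we have $u_i'\in D_K(2L)\subset S_J$.

Adjoin the $u_i'$ to $P_J$, obtaining $P$, and take one step with $S'=S_J^\Lambda\cup\widehat P$. By Lemma 2.4 this gives an $a$-good pair $(\Gamma',S')$ with $\iota\ge\Lambda^{-12}$. The lifted words, in the letters $u_i'^{k_i}\in S'$, are trivial in $B=\Gamma'/\Gamma'^n$. Apply Lemma 2.4 over $\Gamma'$, with a sufficiently large power of $\Lambda$ as parameter. It shows that they are already trivial in $\Gamma'$.

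Send each lifted letter back to $u_i^{k_i}$. Send every other generator in $S'$ to a word of length at most $3W$ in $\Omega$, by deleting extra letters. For $N_2$ large, relations of length at most $100a$ in $\Gamma'$ go to defining relators of $\Gamma$. These short relations form a Dehn presentation of $\Gamma'$. We obtain a $3W$-Lipschitz homomorphism $\psi:\Gamma'\to\Gamma$ that does not increase area. In particular:
$$\text{a word of length }\Lambda^{O(1)}\text{ with value in }\mathcal N(M)\text{ is null in }\Gamma,\text{ with area at most its length.}\tag{4}$$

*(G1).* By (4) and the local-to-global principle, $\Gamma$ has isoperimetric constant and hyperbolicity constant at most some $\delta=\Lambda^{O(1)}$. Consequently every null word of length at most $n^2$ has value in $\mathcal N(M)$.

*(G2).* Conjugate an element $g$ of finite order so that all its powers have length $O(\delta)$. Let $v$ and $w$ be shortest words for $g$ and $g^n$. Then $wv^{-n}$ has value in $\mathcal N(M)$. So does $w$, since $v^n=1$ in $B$. By (4), $g^n=1$.

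*(G3) and the bound on $\iota$.* Put $t=\lceil2c_0\delta\rceil$, $L_0=\lceil3Wat\rceil$ and $k_0=2t\Lambda^{12}+1$. Let $|p|=L_0$, and take at most $k_0+1$ elements $g\in\mathrm{Fix}_t(1,p)$. Lift the relations $gp=pf$, where $|f|\le t$.

Since $\psi$ is $3W$-Lipschitz, the lift $p'$ has length at least $at$. So the lifts of the $g$ lie in a linear set. Such a set has at most $k_0$ elements of length at most $t$. Hence $\mathrm{Fix}_t(1,p)$ has at most $k_0$ elements and generates a cyclic group. It contains no element of order $k$ with $1<k\le k_0$, because the relation $g^k=1$ can be lifted too.

Now let $d(x,y)\ge L_0+c_0(k_0t+\delta)$. The set $\mathrm{Fix}_{c_0\delta}(x,y)$ moves a middle segment of length $L_0$ by at most $t$, so it generates a cyclic group. If one of its elements $g$ has finite order, then $1,g,\dots,g^{k_0}$ all move that segment by at most $t$, as in Lemma 2.2. So $g$ has order at most $k_0$, and $g=1$. Lemma 2.2 now gives (G3).

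An element of infinite order with $\tau\le\delta/k_0$ would have $k_0+1$ powers moving an axis by at most $t$. So $\iota\ge\delta/k_0$.

*Conclusion.* By Lemma 2.4, with parameter $\Lambda^{O(1)}$, the image of $\Omega$ in $\Gamma$ injects into $\Gamma/\Gamma^n$, which is a quotient of $Q$. An element of $D(L)$ that is trivial in $Q$ is therefore a null word of length one in $\Gamma$. So it lies in $\mathcal N(M)$. ∎

## 4. Templates for equations in $B$

We use the standard tower $(\Gamma_j,S_j)$ and its sections $s_j:\Gamma_{j+1}\to\Gamma_j$.

A *configuration of size $M$* consists of at most $M$ expressions of total cost at most $M\ell$, together with at most $M$ relations, each of length at most $M$, that their values satisfy in $B$.

To *cut* an expression is to write it as a product of substrings, called *leaves*, and of powers whose bases are cut in turn. A leaf inside $e$ powers has *weight* $W^e$. The weighted sum of the costs of the leaves is the cost of the expression.

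**Proposition 4.1.** *Fix $m,n,M$ and $\zeta>0$. For large $\ell$, every configuration of size $M$ can be assigned a cutting into boundedly many leaves, a* template, *and a substitution $y:T\to\mathcal X^{\pm1}$.*

*The template records the relations, the shape of the cutting, the costs of the leaves, an index $j$, a finite set $T$, an element $\tilde z\in\Gamma_j*F(T)$ for each leaf $z$, and some auxiliary data. At most $e^{\zeta\ell}$ templates occur, and the following hold.*

- *(T1) Each letter of $T$ occurs at most once in each $\tilde z$. Let $T_z$ be the set of letters that occur.*
- *(T2) Replace every leaf $z$ by $\tilde z$, turning each expression $E$ into an element $\tilde E$. The images of the $\tilde E$ under any homomorphism to $B$ satisfy the relations.*
- *(T3) The substitution $y$ takes $\tilde z$ to the value of $z$ in $\Gamma_j$. It takes each prefix ending just before or after a letter of $T$ to an element equal in $B$ to a member of $D(\ell)$.*
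- *(T4) The restriction of $y$ to $T_z$ is determined by the template and the value of $z$ in $\Gamma_j$.*

*Proof.* Let $\xi>0$ be small. Constants $C$ may depend on $m,n,M$, but not on $\xi$ or $\ell$.

A *table* in a group is a finite set $\mathcal T$ of triples $(f,g,fg)$. It presents a group $B(\mathcal T)$ in the variety of exponent $n$, with a generator $[g]$ for each entry and relations $[f][g]=[fg]$. A true relation of length $k$ can be made to hold in $B(\mathcal T)$ by adding $k$ triples, one for each prefix. A relation $[u^k]=[u]^k$ with $|k|\le n$ needs $O(\log n)$ triples, by repeated squaring.

By (S1), a table $\mathcal T$ in $\Gamma_{j+1}$ therefore gives a table $s_j\mathcal T$ in $\Gamma_j$ such that $[g]\mapsto[s_jg]$ defines a homomorphism $B(\mathcal T)\to B(s_j\mathcal T)$, and
$$|s_j\mathcal T|=O(\log n)\,|\mathcal T|\le\tfrac12\Lambda|\mathcal T|.\tag{5}$$

**Step 1. At most scales the expressions nearly agree with their sections.**

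The *strings* of the configuration are its expressions and the bases of all their powers, at all depths. Their total cost is at most $2M\ell$. Call a power *$j$-large* if its cost exceeds $\Lambda^{j-2}$, and let $e_j$ be the number of these. Summing a geometric series for each power gives $\sum_je_j\Lambda^j\le C\ell$.

Remove the $j$-large powers from the expressions and from the bases of $j$-large powers. What remains is at most $M+2e_j$ substrings, the *$j$-segments*. Let $b_j$ be the least number of cuts that divides the $j$-segments into parts $w$ with $s_j(\bar w)=w$ in $\Gamma_j$. We bound $b_j$ using a potential.

Lay each string along a half-open interval starting at $0$, each block occupying a half-open interval of length its cost. The *level-$i$ points* are the ends of the string and of every block containing a multiple of $\Lambda^{i-2}$. They divide the strings into *level-$i$ pieces*. These partitions get coarser as $i$ grows.

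Let $\|z\|_i$ be the least cost of an expression equal to $z$ in $\Gamma_i$. Let $\Phi_i$ be the sum of $\|z\|_i$ over all level-$i$ pieces. Then $\Phi_i$ is nonincreasing and lies in $[0,2M\ell]$.

Each $j$-segment is a union of level-$j$ pieces of cost at most $\Lambda^{j-2}$. Group them into consecutive *steps*, each with $\sum\|z\|_j$ between $\Lambda^{j-2}$ and $2\Lambda^{j-2}$, except that the last may be smaller. Each step has value in $S_j$.

Cut each sequence of steps greedily into parts that equal their sections. Considering every second cut, we find at least $b_j/2$ disjoint intervals that differ from their sections. By (S3), each contains an interval $v$ of $k\ge\Lambda^5(|\bar v|+1)$ steps. The pieces of $v$ have $\sum\|z\|_j\ge(k-1)\Lambda^{j-2}$, whereas
$$\|v\|_{j+1}\le\Lambda^{j+1}|\bar v|\le k\Lambda^{j-4}.$$
So, for $p\ge1$, each such $v$ contributes at least $\Lambda^j$ to $\Phi_j-\Phi_{j+p}$, unless a level-$(j+p)$ point lies in its interior. Counting those points gives
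$$b_j\Lambda^j\le2(\Phi_j-\Phi_{j+p})+C\ell\Lambda^{-p}+C(1+e_j)\Lambda^j.\tag{6}$$

**Step 2. A small table.**

Let $J$ be least with $\Lambda^{J-2}\ge M^2\ell$. The relations hold in $\Gamma_J$, by Lemma 2.4. Choose a table $\mathcal T_J$ of size at most $C$ such that the symbols $[E]$ of the expressions satisfy them.

For $j<J$, let $\Pi_j$ be a table in $\Gamma_j$ that builds the $j$-segments from their parts, and the expressions from the $j$-segments. It has size at most $C(1+e_j+b_j)$. With $\bar\Pi_j$ its image in $\Gamma_{j+1}$, put
$$\mathcal T_j=\Pi_j\cup s_j(\bar\Pi_j\cup\mathcal T_{j+1}).$$
Every part equals its section, so $[s_j\bar E]=[E]$ in $B(\mathcal T_j)$. By downward induction, the $[E]$ satisfy the relations in $B(\mathcal T_j)$.

By (5),
$$|\mathcal T_j|\Lambda^j\le\tfrac12|\mathcal T_{j+1}|\Lambda^{j+1}+C(1+e_j+b_j)\Lambda^j.$$
Summing and using (6), we get
$$\sum_{J-I\le j<J}(|\mathcal T_j|+e_j+1)\Lambda^j\le C\ell\,(p+I\Lambda^{-p}).$$
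Choose $p$ and then $I$ large, independently of $\ell$. Some $j\in[J-I,J)$ then satisfies
$$(|\mathcal T_j|+e_j+1)\Lambda^j\le\xi^2\ell.\tag{7}$$

Fix this $j$. Cut the $j$-segments into at most $C\xi\ell/\Lambda^j$ leaves, each of cost at most $\Lambda^j/\xi$. Extend $\mathcal T_j$ to a table $\mathcal T^+$, of size at most $C\xi\ell/\Lambda^j$, that also builds the segments from their leaves. Since $J-j\le I$, both the size of $\mathcal T^+$ and the $S_j$-lengths of its entries are bounded independently of $\ell$.

**Step 3. Descent to the free group.**

Put $\sigma=s_0\cdots s_{j-1}:\Gamma_j\to F$. For $i<j$, a *level-$i$ loop* is a reduced word $s_0\cdots s_{i-1}(h^n)$, where $h$ generates some $E(u)$, $u\in P_i$. It is trivial in $\Gamma_j$. There are at most $e^{C\Lambda^i}$ level-$i$ loops.

The relation in (S1) has length at most $12$, so it splits into at most $12$ triples. Induction gives, for each triple in $\mathcal T^+$, an identity in $F$ that expresses $\sigma(f)\sigma(g)\sigma(fg)^{-1}$ as a product of conjugates of loops. At most $12^{j-i}$ of these loops have level $i$. By (S1) and (S2), all words involved have length at most $\ell^C$.

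Record the following *pattern*: the shape of the table, the loops in each identity, the lengths of all the reduced words involved, and the amounts cancelled when each identity is multiplied out from left to right. The loops can be chosen in at most
$$\exp\Bigl(C|\mathcal T^+|\sum_{i<j}12^{j-i}\Lambda^i\Bigr)\le e^{C\xi\ell}$$
ways. Since $12^j\le C\sqrt\ell$, the remaining data, including the levels of the loops, have $e^{o(\ell)}$ possibilities.

Use one copy of the word $\sigma(g)$ for each entry $g$. Identify oriented letter positions whenever they cancel in one of the identities. In a class that meets a loop, keep the actual letter, which the pattern determines. Give every other class a new free letter, and let $y$ send it to the actual letter.

The identities survive this relabelling, and the loops are unchanged. Evaluating the kept letters in $\Gamma_j$, we obtain elements $\tilde g\in\Gamma_j*F(T)$ that satisfy all the triples of $\mathcal T^+$ and depend only on the pattern. This gives (T2) and the first part of (T3). Property (T4) holds because the values of the letters of $\tilde z$ can be read from $\sigma(z)$.

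For the prefix bound, put $z_i=s_i\cdots s_{j-1}(z)$ and $z_j=z$. By (S2), $|z_i|\le n^{2(j-i)}|z_j|$, and $|z_j|\le C/\xi$. In a hyperbolic graph, a geodesic lies within logarithmic distance of any path with the same ends. So by (S2), each vertex of $[1,z_i]$ differs in $B$ from a vertex of $[1,z_{i+1}]$ by an element of cost at most $C\Lambda^i(j-i+\log(1/\xi))$. Sum over $i$. Every prefix of $\sigma(z)$ equals in $B$ an element of cost at most $C\Lambda^j/\xi\le C\xi\ell\le\ell$.

**Step 4. Removing repeated letters.**

Write the $\tilde g$ in normal form, as letters of $T^{\pm1}$ separated by coefficients in $\Gamma_j$. For each triple of the *smaller* table $\mathcal T_j$, the equation $\tilde f\tilde g=\widetilde{fg}$ pairs occurrences of letters in three runs of consecutive pairs. Within a run the coefficients match.

Call the resulting equivalence classes of occurrences *tracks*, and give each track its own letter. For a segment $g=z_1\cdots z_k$, reduce $\tilde z_1\cdots\tilde z_k$ to $\tilde g$. Surviving occurrences inherit their tracks. Each cancelled pair gets a new letter, which occurs once in each of two different leaves. Properties (T2)–(T4) persist. The survivors from any one leaf form an interval of $\tilde g$.

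Call an occurrence *extreme* if it is first or last in some run. Call a track *singular* if it contains an extreme occurrence. There are at most $12|\mathcal T_j|$ extreme occurrences.

On each side, all occurrences of a nonsingular track have the same neighbouring coefficient and the same neighbouring signed track. So the nonsingular tracks form chains. A chain cannot close up, because the words are finite. It cannot fold back through a subword $tut^{-1}$, because that would force $u=u^{-1}\ne1$. Thus each chain is a sequence of distinct tracks that always occurs as a whole, between singular tracks.

There are $O(|\mathcal T_j|)$ chains. To see this, consider the occurrences just beyond one end of a chain. If none were extreme, they would be closed under pairing and would form a nonsingular track, which is impossible. So each end of a chain is adjacent to an extreme occurrence.

We now select some leaves. For each singular track, select a leaf containing it, if there is one. For each end of each chain, select a leaf containing the longest terminal portion at that end. If a nonsingular track occurs twice in a leaf, that leaf contains the portion of its chain from this track to an end. So every letter that is repeated in some leaf occurs in a selected leaf.

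Replace all letters of the selected leaves, wherever they occur, by their values under $y$. This gives (T1) and preserves (T2)–(T4). To record these values it suffices to record the values of the selected leaves. By (7), there are at most $\exp(C|\mathcal T_j|\Lambda^j/\xi)\le e^{C\xi\ell}$ possibilities.

The shapes, the costs and the index $j$ have polynomially many possibilities. So there are at most $e^{C\xi\ell+o(\ell)}$ templates. Take $\xi$ small. ∎

## 5. Killing the relators

Consider a configuration whose expressions include $g_1,\dots,g_n$, each of cost at most $L$, and relators $r_1,\dots,r_\nu\in R$, written as plain words. Suppose it has a cutting and elements $\tilde z$ satisfying (T1)–(T3). Here $\Gamma_j$ may be replaced by any coefficient group with a homomorphism to $B$.

For $I\subset\{1,\dots,\nu\}$, write $z\in I$ if $z$ is a leaf of some $r_i$ with $i\in I$, and put $T_I=\bigcup_{z\in I}T_z$. Given finitely valued random variables indexed by $T$, write $\mathrm H(T')$ for the joint Shannon entropy of those indexed by $T'\subset T$.

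**Lemma 5.1.** *Suppose there are such random variables, and constants $0<\varepsilon\le1\le C_0$, with*
$$\mathrm H(T_z)\le C_0\operatorname{cost}(z)\ \text{ for all }z,\qquad 2\mathrm H(T_I)-\sum_{z\in I}\mathrm H(T_z)\ge\varepsilon\ell|I|\ \text{ for all }I.\tag{8}$$
*Then there is a homomorphism $\phi$ to $B$ that kills every $\tilde r_i$, such that $\phi(\tilde g_i)$ is the image of some $g_i'\in D_K(2L)$ with $g_i'g_i^{-1}\in\mathcal N(N)$. Here $K$ depends only on $n,\varepsilon,C_0$, and $N$ only on these and an upper bound for $L/\ell$.*

*Put $\theta=\varepsilon/(2C_0)$. If the $g_i$ have total cost less than $\theta\ell$, or if the $\tilde g_i$ involve no letter of $T$, then we may take $g_i'=g_i$.*

*Proof.* Let $\deg_i(t)$ be the number of leaves of $r_i$ containing $t$. By (T1), this is the number of occurrences of $t$ in those leaves. Put $\deg_I=\sum_{i\in I}\deg_i$. Let $\operatorname{wt}(t)$ be the total weight of the leaves of the $g_i$ containing $t$, and let $\chi$ be the total cost of the $g_i$.

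Given an order on $T$, let $\mu(t)\ge0$ be the entropy of the variable indexed by $t$, conditioned on its predecessors. The chain rule gives $\mathrm H(T')\ge\sum_{t\in T'}\mu(t)$, with equality for initial segments. Hence
$$\sum_t\mu(t)\operatorname{wt}(t)\le C_0\chi,\qquad\sum_t\mu(t)\deg_i(t)\le C_0\ell.\tag{9}$$
If $T_I$ is an initial segment, then also
$$\sum_{t\in T_I}\mu(t)\bigl(2-\deg_I(t)\bigr)\ge\varepsilon\ell|I|.\tag{10}$$
In particular, every nonempty $I$ has a letter with $\deg_I(t)=1$.

*Choosing pivots.* We renumber the relators greedily. Suppose $r_1,\dots,r_{k-1}$ and numbers $\omega_1,\dots,\omega_{k-1}$ have been chosen. Among the letters occurring exactly once in the remaining relators, choose the *pivot* $t_k$ to minimise
$$\operatorname{wt}(t)+(1+\theta)\sum_{i<k}\deg_i(t)\,\omega_i.$$
Let $\omega_k$ be the minimum, and let $r_k$ be the remaining relator containing $t_k$. A letter that becomes eligible at the next step occurs in $r_k$. So $0\le\omega_1\le\omega_2\le\cdots$.

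For a letter $t$ occurring in the relators, put $\omega(t)=\sum_i\deg_i(t)\omega_i$. Put $\omega^*(t)=\omega_k$, where $r_k$ is the last relator containing $t$. Then
$$2\omega^*(t)-\omega(t)\le\operatorname{wt}(t)+\theta\,\omega(t).$$
Indeed, if $\deg_k(t)\ge2$, the left side is at most zero. Otherwise $t$ was eligible at step $k$, and the inequality follows from minimality.

Order $T$ so that all the sets $T_{\{k,\dots,\nu\}}$ are initial segments. Multiply (10) for $I=\{k,\dots,\nu\}$ by $\omega_k-\omega_{k-1}$, where $\omega_0=0$, and sum over $k$. Using (9), we get
$$\varepsilon\ell\sum_k\omega_k\le\sum_t\mu(t)\bigl(2\omega^*(t)-\omega(t)\bigr)\le C_0\chi+\theta C_0\ell\sum_k\omega_k.$$
Therefore
$$\sum_k\omega_k\le\frac{\chi}{\theta\ell}.\tag{11}$$
This bound does not depend on the number of relators.

*Solving for the pivots.* Put $\phi(t)=y(t)$ for letters that are not pivots, and $\phi(t_k)=\gamma_ky(t_k)$, with $\gamma_k$ to be determined. By (T3), $\phi(\tilde z)$ is $z$ multiplied on the left by one conjugate of $\gamma_k^{\pm1}$ for each pivot $t_k$ in $\tilde z$. The conjugators lie in $D(\ell)$. The same holds for a whole relator, with conjugators in $D(2\ell)$.

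The relator $r_k$ contains $t_k$ once and no earlier pivot. So the equations $\phi(\tilde r_k)=1$ can be solved for $\gamma_\nu,\dots,\gamma_1$ in turn. Each $\gamma_k$ is a conjugate of a product of $r_k^{\pm1}$ and of one conjugate of $\gamma_i^{\pm1}$ for each other pivot occurrence $t_i$ in $r_k$.

This describes a forest. Its roots are the pivot occurrences in the leaves of the $g_i$. A node of type $t_k$ has one child for each other pivot occurrence in $r_k$. Give each node the weight of the leaf containing its root.

Inserting the corresponding expressions at the leaves defines $g_i'$. Each node adds cost at most $9\ell$ times its weight. By the recursion defining $\omega_k$, the sum of $\text{weight}\cdot(1+\theta)^{\text{depth}}$ over nodes of type $t_k$ equals $\omega_k$. So (11) gives
$$\sum_{\text{nodes}}\text{weight}\cdot(1+\theta)^{\text{depth}}\le\frac{\chi}{\theta\ell}\le V:=\frac{nL}{\theta\ell}.\tag{12}$$
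This bounds the number of nodes and the number of powers containing any root. Hence $g_i'g_i^{-1}\in\mathcal N(N)$. In either of the two special cases in the statement, the forest is empty.

*Using extra letters.* Call a node *light* if its subtree has at most $K/9$ nodes, and *heavy* otherwise. A light subtree has value in $D(K\ell)\cap\mathcal N(K)$. Replace each maximal light subtree by one extra letter. These letters add total cost at most $V\ell/K$.

For any integer $b\ge0$, the nodes of depth greater than $b$ have total weight at most $V(1+\theta)^{-b}$. The heavy nodes of any one depth have disjoint subtrees, so their total weight is at most $9V/K$. The total added cost is therefore at most
$$\frac{nL}{\theta}\Bigl(\frac1K+9(1+\theta)^{-b}+\frac{81(b+1)}K\Bigr).$$
Choose $b$ and then $K$ to make this at most $L$. ∎

## 6. Proofs of the theorems

As in [KM], it is enough to inject a large ball. By the solution of the restricted Burnside problem [Z], finite $2$-generated groups of exponent dividing $n$ have bounded order. The subgroup $\langle x_1,x_2\rangle$ of $B$ is infinite [A]. So there is $\varrho=\varrho(n)$ such that $Q$ is infinite whenever no nontrivial element of $B$, given by a word in $x_1,x_2$ of length at most $\varrho$, dies in $Q$.

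### Theorem A, parts 1 and 2

In the sphere and ball models, represent the relators by shortlex geodesic words. Let $\beta>0$ be the logarithmic growth rate of $B$ [A]. Put $\varepsilon=1-\eta-d$ in the Gromov model, and $\varepsilon=\min\{1,(1-2d)\beta/2\}$ in the other two. Let $C_0=C_0(m,n)$ be the constant of §3.1.

Choose the constants in this order: $K$ from Lemma 5.1; then $\lambda=\lambda_0(K,n)$; then $N$ from Lemma 5.1; then $M$ from Theorem 3.3.

Consider an instance of Definition 3.2. Write each $w(g_1,\dots,g_n)$ as a product of conjugates of relators. Listing the $g_i$, the conjugators and the distinct relators used gives a configuration whose size is bounded independently of $\ell$. Apply Proposition 4.1 so that there are at most $e^{\zeta\ell}$ templates, where $\zeta=\varepsilon/10$. We let the template also record which expressions are relators.

Say that a template is *realised* if it belongs to such a configuration, with relators having distinct indices in the sample. Call it *likely* if it is realised with probability at least $e^{-2\zeta\ell}$. With probability at least $1-e^{-\zeta\ell}$, every realised template is likely. We verify (8) for each likely template.

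Condition on its realisation and choose a realising configuration by a fixed rule. The $y(t)$ become random variables. Write $z^\circ$ for the value of a leaf $z$ in $\Gamma_j$. By (T3) and (T4),
$$\mathrm H(T_z)\le\mathrm H(z^\circ)\le C_0\operatorname{cost}(z),\qquad\mathrm H\bigl((z^\circ)_{z\in I}\bigr)\le\mathrm H(T_I).\tag{13}$$
A prescribed tuple of $|I|$ relators appears at distinct indices with probability at most $|\Sigma|^{(d-1)|I|}$. Therefore
$$\mathrm H\bigl((r_i)_{i\in I}\bigr)\ge(1-d)|I|\log|\Sigma|-2\zeta\ell.\tag{14}$$

**Gromov model.** Let $N_k(g)$ count the reduced words of length $k$ with value $g\in\Gamma_j$. Two words equal in $\Gamma_j$ are equal in $B$. Removing their common suffix, as in [KM, Lemma 8.3], gives
$$\sum_gN_k(g)^2\le\sum_{i=0}^k2q^{k-i}c_{2i}\le q^{2\eta k+o(\ell)}\qquad(k\le\ell).$$
Let $z$ be a leaf of a relator, of length $k$, and let $p$ be the law of $z^\circ$. By Jensen's inequality,
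$$\mathrm H(z^\circ)+2\mathrm H(z\mid z^\circ)\le\mathbb E\log\frac{N_k(z^\circ)^2}{p(z^\circ)}\le2\eta k\log q+o(\ell).$$
The number of leaves is bounded. Summing over them and using (13), we get
$$2\mathrm H\bigl((r_i)_{i\in I}\bigr)\le2\mathrm H(T_I)-\sum_{z\in I}\mathrm H(T_z)+2\eta|I|\ell\log q+o(\ell).$$
Since $|\Sigma|\ge q^\ell$, inequality (14) now gives, for nonempty $I$ and large $\ell$,
$$2\mathrm H(T_I)-\sum_{z\in I}\mathrm H(T_z)\ge2(1-\eta-d)|I|\ell\log q-5\zeta\ell\ge\varepsilon\ell|I|.$$

**Sphere and ball models.** Subwords of shortlex geodesics are shortlex geodesics. So a relator leaf of length $k$ has $\mathrm H(T_z)\le\beta k+o(\ell)$. The values of the leaves determine the relators, and $\log|\Sigma|\ge\beta\ell$ by submultiplicativity. Hence (13) and (14) give
$$2\mathrm H(T_I)-\sum_{z\in I}\mathrm H(T_z)\ge(1-2d)\beta\ell|I|-5\zeta\ell\ge\varepsilon\ell|I|.$$

**Conclusion.** Condition (8) concerns only the template. So with probability at least $1-e^{-\zeta\ell}$, Lemma 5.1 applies to all these configurations. By (T2), $R$ is then $(K,\lambda,N,M)$-liftable.

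Let $g$ be a word of length less than $\theta\ell$ that is trivial in $Q$. By Theorem 3.3, $g\in\mathcal N(M)$. Apply the last assertion of Lemma 5.1 to this single relation. It gives $g=g'=1$ in $B$. This proves injectivity on the ball of radius $\theta\ell/3$, and hence infiniteness for large $\ell$. ∎

### Theorem A, part 3

Here $\ell=3$. Cut every expression into single letters and put $\tilde z=z$ in
$$F=F(x_1,x_2)*F(T),\qquad T=\{x_3,\dots,x_m\}.$$
Properties (T1)–(T3) are immediate. Take independent random variables of entropy $1$, so that $\mathrm H(T')=|T'|$.

For fixed $k$ and $v$, the expected number of $k$-sets of sampled relators using at most $v$ letters of $T$ is at most a constant times $m^{3dk+v-3k}$. So, with probability tending to $1$, every set $I$ of relators up to any fixed size satisfies $|T_I|\ge3(1-d)|I|$. This gives (8) with $C_0=1$ and $\varepsilon=1-2d$.

Choose $K,\lambda,N,M$ as before, with $\lambda\ge\Lambda\varrho$ as well. None of them depends on $m$. With probability tending to $1$, $R$ is liftable. A word in $x_1,x_2$ of length at most $\varrho$ that dies in $Q$ then lies in $\mathcal N(M)$. It contains no letter of $T$, so it is trivial in $B$ by Lemma 5.1. Thus $Q$ is infinite. ∎

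### Sharpness

In the Gromov model, triviality for $d>1-\eta$ is [KM, Proposition 8.4]. For $d>1/2$, the random triangular group already has order at most two [Żu, O2], so $Q$ is trivial.

In the ball model, let $d>1/2$. The ball of radius $\ell-1$ has at least $|\Sigma|/(2m+1)$ elements. With probability tending to $1$, the first half of the sample contains at least a constant times $|\Sigma|^d$ distinct elements $g$ of that ball. Since $2d>1$, with probability tending to $1$ the second half contains, for each $i$, one of the elements $gx_i$. Then $Q=1$.

### Theorem B

By monotonicity we may take $d=d_0$. With probability tending to $1$, the group $G=F/\langle\!\langle R\rangle\!\rangle$ is torsion-free, non-elementary and $\delta$-hyperbolic, and satisfies a linear isoperimetric inequality, with constants depending only on $d$ [GM, §§1–2].

By [GM, Theorem 1.4], which is due to Coulon and Coulon–Gruber, the following suffices. If $|\mathrm{Fix}_{800\delta}(x,y)|\le k_0$ whenever $d(x,y)\ge L_0$, then $G/G^n$ is infinite for all $n\ge n_1(\delta,L_0,k_0)$. Passing to a subsegment, we need only bound $|\mathrm{Fix}_t(1,p)|$ for $t=1600\delta$ and all $p$ of one length depending only on $d$.

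Put $\theta=(1-2d)/2$ and $K_1=1+9/\theta$. Let $|p|=\lceil4atK_1\rceil$ and $k=\lceil16tK_1\rceil+3$. Suppose $g_1,\dots,g_k$ are distinct elements with $g_ip=pf_i$ and $|g_i|,|f_i|\le t$.

These relations use boundedly many relators, so (8) holds as in part 3. The proof of Lemma 5.1, up to (12), works with $F$ in place of $B$. Give weight $1$ to the leaves of the $g_i$ and $f_i$. We obtain preimages in $F$ with
$$g_i'p'=p'f_i',\qquad\sum_i(|g_i'|+|f_i'|)\le2ktK_1.$$
At least half of the $g_i'$ lie in $\mathrm{Fix}_{4tK_1}(1,p')$. This set is linear, because $F$ is $a$-good and $|p'|\ge|p|$. So it has at most $8tK_1+1$ elements, contradicting the choice of $k$. ∎
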